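\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bC}{\mathbf C}
\newcommand{\bP}{\mathbf P}
\newcommand{\bd}{\mathbf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

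\title[Uniqueness of the blow-up at pairs of planes]{\L ojasiewicz inequality and uniqueness of the blow-up at pairs of planes for special Lagrangian currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a \L ojasiewicz inequality for special Lagrangian currents near a union of two distinct planes, in every dimension and whatever the dimension of their intersection. Such a cone has in general a non-isolated singularity, along which the two sheets of the current may be joined by necks. We control the necks without describing them. It follows that a special Lagrangian cycle in a Calabi--Yau manifold has a unique tangent cone, approached at a logarithmic rate, at every point where one blow-up is a pair of planes. This includes planes meeting in codimension two, the basic singularity of the top stratum. We assume neither exactness of the current nor absence of gaps in its singular set.
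\end{abstract}

\maketitle

\section{Introduction}

This paper concerns special Lagrangian currents close to a pair of planes. Let $g,J,\omega,\Omega$ be the standard metric, complex structure, symplectic form and holomorphic volume form of $\C^n$. By \cite{HL}, $\operatorname{Re}\Omega$ is a calibration, and the currents it calibrates are called \emph{special Lagrangian}. A \emph{pair of planes} is a current $\bP=P_1+P_2$, where $P_1\ne P_2$ are special Lagrangian $n$-planes through the origin, each with multiplicity one. The following definition allows us to treat curved ambient spaces.

\begin{definition}
Let $\Lambda\ge0$. A locally integral $n$-current $T$ without boundary in $B_9\subset\C^n$ is \emph{$\Lambda$-special Lagrangian} if there are a metric $g'$ and a closed complex $n$-form $\Omega'$ on $B_9$, with $\|g'-g\|_{C^3}+\|\Omega'-\Omega\|_{C^3}\le\Lambda$, such that $\operatorname{Re}\Omega'$ calibrates $T$ in the metric $g'$, while $\omega$ and $\operatorname{Im}\Omega'$ vanish on the tangent planes of $T$.
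\end{definition}

We write $T_r$ for the image of $T$ under $x\mapsto x/r$, and $x^\perp$ for the component of $x$ normal to $T$. Distances are measured by
$$
\bd(T,S):=\sup\Big\{\Big|\int f\,d\|T\|-\int f\,d\|S\|\Big|\,:\,f\in C^1_c(B_9),\ \operatorname{Lip}f\le1\Big\}.
$$
Fix a pair of planes $\bC$ and let $\psi(x):=(1-|x|^2)_+^3$. The \emph{renormalized mass} and the \emph{radial excess} of $T$ are
$$
E(T):=\int\psi\,d\|T\|-\int\psi\,d\|\bC\|,\qquad v(T):=\Big(\int_{B_8}|x^\perp|^2\,d\|T\|+\Lambda\Big)^{1/2}.
$$
In \eqref{e:W} we define a third quantity $W(T)\ge0$, which measures how far $T$ is from being a pair of planes. It tends to zero with $\bd(T,\bC)+\Lambda$.

\begin{theorem}[\L ojasiewicz inequality at a pair of planes]\label{t:loj}
Let $\bC$ be a pair of planes in $\C^n$ whose intersection has positive dimension. There are $\gamma\in(0,1)$, depending only on $n$, and $\eps,C>0$, depending on $\bC$, with the following property. If $T$ is $\Lambda$-special Lagrangian and $\bd(T,\bC)+\Lambda\le\eps$, then
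\begin{gather}
W(T_{1/8})\le\tfrac12W(T)+C\,v(T),\label{e:decay}\\
|E(T)|\le C\,\big(W(T)+v(T)\big)^{1+\gamma}.\label{e:loj}
\end{gather}
\end{theorem}

For a multiplicity-one cone with smooth link, inequalities of this kind come from the analyticity of the area functional. This is how Simon \cite{Si1} removed the integrability assumption from the uniqueness theorem of Allard and Almgren \cite{AA}. It also underlies the (log-)epiperimetric inequality of Engelstein, Spolaor and Velichkov \cite{ESV}, who point to higher order singularities as the harder case left open. When the link is singular, nearby currents need not be graphs over it, and analyticity is of no direct use. Already a pair of planes can be a limit of connected special Lagrangians, such as the products of the necks of Lawlor \cite{La} with a Euclidean factor.

Theorem \ref{t:loj} gives our main result. At a point $p$ of a Calabi--Yau manifold we use Darboux coordinates centered at $p$, in which the metric and the holomorphic volume form are standard at the origin.

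\begin{theorem}[Uniqueness of the blow-up]\label{t:uniq}
Let $T$ be a special Lagrangian integral current without boundary in an open subset of a Calabi--Yau manifold of complex dimension $n$. Suppose that one tangent cone of $T$ at a point $p$ is a pair of planes $\bC$. Then $\bC$ is the only tangent cone at $p$, and there are $\gamma=\gamma(n)>0$ and $C,r_0>0$ such that
\begin{equation}\label{e:rate}
\bd(T_r,\bC)\le C\,|\log r|^{-\gamma}\qquad\text{for }0<r<r_0.
\end{equation}
Likewise, if a special Lagrangian cycle in $\C^n$ has a pair of planes as one tangent cone at infinity, then it has no other.
\end{theorem}

For transverse planes the link is smooth and the result is classical \cite{AA,Si1}. For the other pairs the closest earlier results are the following.

Collins and Li \cite{CL} proved uniqueness of multiplicity-one cylinders $C\times\R^k$ for exact special Lagrangians, when $C$ is integrable and has a smooth \emph{connected} link. Connectedness excludes all pairs of planes, and every singular cone with two-dimensional cross section \cite[Remark 1.6]{CL}. Ye \cite{Ye} showed that cylinders over disconnected links occur at singular points where the sheets of the special Lagrangian do not separate. Y.~Li \cite{Li} recently treated three-dimensional special Lagrangians whose tangent cones have immersed links with transverse double points. His simplest example is two $3$-planes meeting along a line, so our contribution concerns $n\ge4$. There the singular set of the link can have positive dimension, and the two planes can open up at very different rates in different directions.

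For general area-minimizing currents, De Lellis, Minter and Skorobogatova \cite{DMS} and Krummel and Wickramasekera \cite{KW} proved uniqueness at $\mathcal H^{n-2}$-almost every point. Their decay estimates at unions of planes require, as in \cite{Si2}, that the points of high density leave no large gaps along the axis. In codimension one, uniqueness of certain cylinders at every point is due to Simon \cite{Si3}, Sz\'ekelyhidi \cite{Sz} and Lihn \cite{Lihn}.

\begin{corollary}[Points of density two]\label{c:top}
Let $T$ be as in Theorem \ref{t:uniq}, and let $p$ be a point of density $2$ at which some tangent cone is invariant along an $(n-2)$-dimensional subspace. Then this cone is either a plane with multiplicity two or the only tangent cone at $p$. Moreover, in $\C^n$ every special Lagrangian cone sufficiently close to a given pair of planes is a pair of planes.
\end{corollary}

\begin{remark}
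These results fall short of the general uniqueness problem. We do not treat a plane with multiplicity two, unions of three or more planes, or area-minimizing currents that are not Lagrangian. We also do not claim that the rate \eqref{e:rate} is optimal.
\end{remark}

\subsection{Idea of the proof of Theorem \ref{t:loj}}
A pair of planes near $\bC$ can be written, in unitary coordinates $(\xi,y+i\eta)\in\C^d\times\C^k$, as
$$
P_1=\Pi_1\times\{\eta=Zy\},\qquad P_2=\Pi_2\times\{\eta=-Zy\},
$$
where $\Pi_1,\Pi_2$ are uniformly transverse and $z=\|Z\|$ is small. Suppose that this pair approximates $T$ and that $\Lambda=0$. The function $\eta$ is harmonic on $T$, and is close to $Zy$ on one sheet and to $-Zy$ on the other. Across a neck it must pass from one value to the other, and this costs Dirichlet energy. Green's identity bounds the cost by $z\,v(T)$. Since $T$ is Lagrangian, the same energy measures how $T$ varies in the directions $y$, and so it controls the whole excess $H$ of $T$ relative to the pair. We arrive at $H\lesssim zv$, which is the content of \eqref{e:decay}.

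To carry this out we must divide $T$ into two sheets without knowing the shape of the necks. We stretch the directions $\eta\mp Zy$ by the factor $z^{-12/13}$ and assign each point to the plane that is then nearer. The main estimate, Proposition \ref{p:neck}, says that the undecided points have mass at most $Cz^{-2+1/13}H$. They enter Green's identity with a factor $z^2$, so they can be absorbed.

The calibration then gives $|E|\lesssim z^{1/52}v$. This proves \eqref{e:loj} unless $z$ exceeds a small power of $v$. In that case the planes are well separated away from a subspace of codimension at least three, and harmonic approximation supplies the missing power.

Some of these ingredients have precedents. The harmonic functions $\eta$ and the use of the calibration to estimate the mass appear in \cite{CL}. The weighted first variation estimates are in the spirit of \cite{Si2}. The principle that an obstructed deformation forces a definite radial excess is from \cite{Sz}; see also \cite{Lihn}.

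\subsection{Organization of the paper}
Section \ref{s:loj} contains the proof of Theorem \ref{t:loj}. Section \ref{s:app} derives Theorem \ref{t:uniq} and Corollary \ref{c:top}. For the standard facts on currents that we use (monotonicity, compactness, the constancy and homotopy formulas, and Allard's theorem) see \cite{Sim}.

\section{The \L ojasiewicz inequality via the energy of the necks}\label{s:loj}

\subsection{Preliminaries}
Let $\bC=P^0_1+P^0_2$, $V:=P_1^0\cap P_2^0$, $k:=\dim V\ge1$ and $d:=n-k$. In this section $T$ is $\Lambda$-special Lagrangian and $\bd(T,\bC)+\Lambda\le\eps$, with $\eps$ small. Constants $C,c>0$ depend only on $\bC$ unless indicated. Integrals are taken with respect to $\mu:=\|T\|$, except for functions defined on a plane. The operators $\nabla$ and $\dv$ are tangential, $\bar\nabla$ is the Euclidean gradient, and $e=e^\top+e^\perp$ is the splitting of a vector along $T$.

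Since $T$ minimizes mass for $g'$, we have $cs^n\le\mu(B_s(x))\le Cs^n$ for $x\in\spt T\cap B_8$ and $s\le1/2$. As $\eps\to0$, $T$ converges to $\bC$ locally in $B_9$ as a current, as a varifold and in the Hausdorff sense. Indeed, any limit is calibrated and has mass measure $\|\bC\|$.

Stationarity for $g'$ gives
\begin{equation}\label{e:var}
\Big|\int\dv X\Big|\le C\Lambda\int\big(|X|+|\nabla X|\big)
\end{equation}
for every Lipschitz field $X$ supported in $B_8$. (The first variation formula extends to such fields by mollification, since $\mu$ is rectifiable.) Let $u$ be the orthogonal projection onto a real subspace and let $0\le\beta\le1$ be a cutoff. Taking $X=\beta^2u$ we get
\begin{equation}\label{e:cacc}
\int\beta^2|\nabla u|^2\le C\int|u|^2|\nabla\beta|^2+C\Lambda.
\end{equation}
Our cutoffs may be discontinuous on a closed $\mu$-null set, but $\beta^2u$ will always be Lipschitz.

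Suppose that part of $T$ is a graph $\{x+Jw(x)\}$ over a special Lagrangian plane $P$, where $w$ is tangent to $P$ and $|\nabla w|\le1$. Then
\begin{equation}\label{e:graph}
\curl w=0,\qquad|\dv w|\le C(|\nabla w|^2+\Lambda),\qquad|x\cdot\nabla w-w|\le C|(x+Jw)^\perp|.
\end{equation}
Conversely, if $A$ is a small symmetric trace-free endomorphism of $P$, then $e^{JA}P$ is a special Lagrangian plane within $C|A|^2$ of the graph of $JA$.

\smallskip
\noindent\emph{Coordinates adapted to a pair.} Any two Lagrangian planes have the form $\operatorname{diag}(e^{\pm i\alpha_j})\R^n$, with $|\alpha_j|\le\pi/4$, in a suitable unitary basis. If both are special Lagrangian, then $\sum2\alpha_j\in\pi\mathbb Z$. So it is impossible that exactly one angle is nonzero, and $d\ge2$.

Let $\cP$ be a small compact neighborhood of $\bC$ in the manifold of pairs. For $\bP\in\cP$, $d$ of the angles are bounded away from zero and $k$ are small. Hence in unitary coordinates $x=(\xi,y+i\eta)\in\C^d\times\C^k$ we have
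$$
P_i=\Pi_i\times S_i,\qquad S_1=\{\eta=Zy\},\quad S_2=\{\eta=-Zy\},
$$
with $Z$ real and diagonal. We put $z=z(\bP):=\|Z\|$. The spaces $S_i$ are spectral subspaces of products of the projections onto $P_1$ and $P_2$. So they depend smoothly on $\bP$, and $z$ is Lipschitz. Pairs with $z>0$ are dense.

Let $u_i(x)$ be the component of $\xi$ orthogonal to $\Pi_i$, and define the linear maps
$$
a:=(1+Z^2)^{-1/2}\eta,\qquad\ell:=(1+Z^2)^{-1/2}Zy,\qquad\rho_1:=a-\ell,\qquad\rho_2:=a+\ell .
$$
Thus $|\rho_i|$ is the length of the projection onto $JS_i$. We set
$$
h_i:=\dist(\cdot,P_i)=(|u_i|^2+|\rho_i|^2)^{1/2},\qquad h:=\min_ih_i,\qquad U:=\min_i|u_i|.
$$
By transversality, $c|\xi|\le|u_1|+|u_2|\le2|\xi|$.

The tangent planes of $T$ are Lagrangian, so $|e^\perp|=|(Je)^\top|$ for every vector $e$. This has two consequences. First, every complex coordinate $x_j$ satisfies $|\nabla x_j|^2=1$. In particular $\dv\xi=d$, and so $\mu(\{\xi=0\})=0$. Second, since $\C^k=S_i\oplus JS_i$, for $i=1,2$ we have
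\begin{equation}\label{e:lag}
|e^\perp|\le|e||\nabla\rho_i|\quad\text{for }e\in S_i,\qquad|\xi(e^\top)|\le2|e||\nabla\rho_i|\quad\text{for }e\in\{0\}\times\C^k.
\end{equation}

\smallskip
\noindent\emph{The excess.} Let $\iota(x)\in\{1,2\}$ be the index of the plane $P_i^0$ nearest to the tangent plane of $T$ at $x$, with $\iota=1$ in case of a tie. It does not depend on $\bP$. Put $G:=|\nabla\rho_\iota|$. We have $|\nabla\rho_1-\nabla\rho_2|\le Cz$, and $|\nabla u_i|+|\nabla\rho_i|\ge c$ when $i\ne\iota$. Therefore, for both $i$,
\begin{equation}\label{e:label}
|\nabla\rho_i|\le2G+Cz|\nabla u_i|,\qquad G\le2|\nabla\rho_i|+Cz|\nabla u_i|.
\end{equation}
We define
\begin{equation}\label{e:W}
H(T,\bP):=\int_{B_8}(h^2+G^2)+\Lambda,\qquad W(T):=\min_{\bP\in\cP}\frac{H(T,\bP)}{z(\bP)+H(T,\bP)^{1/2}},
\end{equation}
where $0/0=0$. Note that
\begin{equation}\label{e:tri}
H(T,\bP')\le2H(T,\bP)+C|\bP-\bP'|^2.
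\end{equation}
As $\eps\to0$ we have $W(T)\le H(T,\bC)^{1/2}\to0$. Hence a pair attaining the minimum satisfies $H(T,\bP)\to0$ and $\bP\to\bC$.

\subsection{A Hardy inequality}
For a pair with $z>0$ let
$$
R^2:=|\xi|^2+z^{-2}\big(|Zy|^2+|Z\eta|^2\big),\qquad t:=|\xi|/R\in[0,1].
$$
Then $R\le|x|$, $|\bar\nabla R|\le1$ and $|\rho_1-\rho_2|\le2zR$. The form $R^2$ is Hermitian, with at least $d+1$ eigenvalues equal to one, so $\dv(R\bar\nabla R)\ge3$.

\begin{lemma}\label{l:hardy}
Let $0<b\le1/4$, and let $m=1$ or $m=\min\{1,(t/t_0)^4\}$. If $t_0$ and $\Lambda$ are small in terms of $b$, then every Lipschitz $f$ supported in $B_8$ satisfies
$$
\int m\,f^2\,\frac{t^{2b}}{|\xi|^2}\le C_b\int m\,|\nabla f|^2.
$$
\end{lemma}

\begin{proof}
We replace $|\xi|^2$ and $R^2$ by $|\xi|^2+\epsilon$ and $R^2+\epsilon$, keeping the notation, and let $\epsilon\to0$ at the end. Call the two integrals $I$ and $I_1$, and let $I_0:=\int mf^2/R^2$.

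With $q:=|\nabla|\xi||^2\le1$ we have $\dv(\xi/|\xi|^2)=(d-2q)/|\xi|^2$ and $\xi\cdot\nabla\log t\ge q-t$. The derivative $p$ of $\log(mt^{2b})$ with respect to $\log t$ lies in $[2b,5]$. Hence $d-2q+p(q-t)\ge2b-5t$. Using $X=mf^2t^{2b}\xi/|\xi|^2$ in \eqref{e:var}, we find
$$
bI\le C\sqrt{II_0}+C\sqrt{II_1}.
$$
Next, $\dv(\bar\nabla R/R)\ge R^{-2}$ and $|\nabla m|\le8m\,\mathbf 1_{\{t<t_0\}}/|\xi|$. Using $X=mf^2\bar\nabla R/R$, we find
$$
I_0\le C\sqrt{I_0I_1}+C\int_{\{t<t_0\}}mf^2\frac t{|\xi|^2}\le C\sqrt{I_0I_1}+Ct_0^{1/2}I,
$$
where the last term is absent if $m=1$. For small $t_0$ the two inequalities give $I\le C_bI_1$.
\end{proof}

Taking $b=1/4$, $m=1$ and a cutoff for $f$, we obtain
\begin{equation}\label{e:tube}
\mu\big(B_4\cap\{|\xi|\le\tau\}\big)\le C\tau^{3/2}.
\end{equation}
By approximation this also holds when $z=0$.

\subsection{The mass of the necks}
Assume $z>0$, and set
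$$
\delta:=z^{1/13},\qquad M:=\delta/z,\qquad D_i:=(|u_i|^2+M^2|\rho_i|^2)^{1/2},\qquad D:=\min_iD_i.
$$
Then $U\le h\le D\le Mh$. Fix a nonincreasing Lipschitz function $\vartheta$ with $\vartheta=1$ on $[0,1/2]$ and $\vartheta(s)+\vartheta(1/s)=1$. We use two partitions of unity,
$$
\theta_1:=\vartheta(D_1/D_2),\quad\theta_2:=1-\theta_1,\qquad\chi_1:=\vartheta(|u_1|/|u_2|),\quad\chi_2:=1-\chi_1 .
$$
The \emph{neck region} is $N:=\{1/2<D_1/D_2<2\}$. Since $D_1^2+D_2^2=|u_1|^2+|u_2|^2+2M^2(|a|^2+|\ell|^2)$,
\begin{equation}\label{e:onN}
D\ge c\,(|\xi|+\delta R+M|a|)\qquad\text{on }N.
\end{equation}
Finally let $f:=\chi_1|\rho_1|+\chi_2|\rho_2|$. If $h=h_j$, then either $\chi_j=1$ or $|\xi|\le C|u_j|\le Ch$. As $f\le|\rho_j|+2zR$, in both cases
\begin{equation}\label{e:fh}
f\le C(1+z/t)\,h.
\end{equation}

\begin{proposition}\label{p:neck}
If $z>0$ is small and $H=H(T,\bP)$, then
\begin{gather}
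\mu(N\cap B_4)+\sum_i\int_{B_4}\theta_i^2|\nabla u_i|^2+\int_{B_4}D^2\frac{t^{1/2}}{|\xi|^2}\le C\delta z^{-2}H,\label{e:neck1}\\
\int_{B_4\cap\{t\ge\delta^2\}}f^2\frac{t^{1/2}}{|\xi|^2}\le CH,\qquad\int_{B_4}\frac{D^2}{(|\xi|+zR)^2}\le C\delta^{1/2}z^{-2}H.\label{e:neck2}
\end{gather}
\end{proposition}

\begin{proof}
Let $\zeta$ be a cutoff supported in $B_8$ and equal to one on $B_4$. Let $m:=\min\{1,(t/\delta^2)^4\}$, and define
\begin{gather*}
\cN:=\int_N\zeta^2,\qquad\cY:=\int|\nabla(\zeta D)|^2+\sum_i\int\zeta^2\theta_i^2|\nabla u_i|^2,\\
\cI:=\int\zeta^2D^2\frac{t^{1/2}}{|\xi|^2},\qquad\cU:=\int\zeta^2\frac{U^2}{R^2},\qquad\cF:=\int\zeta^2mf^2\frac{t^{1/2}}{|\xi|^2}.
\end{gather*}
We bound each of these in terms of the others, and gain a small factor at the last step.

\smallskip
\noindent\textbf{Step 1: the tilt of the sheets.} By \eqref{e:label}, $|\nabla D_i|\le C|\nabla u_i|+2MG$. Hence $|\nabla\theta_i|\le C\mathbf 1_N(1+MG)/D$. On the support of $\theta_i$ we have $|u_i|\le2D$. So \eqref{e:cacc} with $\beta=\zeta\theta_i$ gives
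$$
\int\zeta^2\theta_i^2|\nabla u_i|^2\le C\cN+CM^2H.
$$
Where $D=D_i$ we have $\theta_i\ge1/2$. Together with Lemma \ref{l:hardy}, this gives
\begin{equation}\label{e:s1}
\cI\le C\cY\le C\cN+CM^2H.
\end{equation}

\smallskip
\noindent\textbf{Step 2: translation along the axis.} We claim that
\begin{equation}\label{e:s2}
\cU\le C\delta^8\,\cI+C\delta^{-16}H.
\end{equation}
Choose $j$ with $|Z_{jj}|=z$. Write $s:=y_j$, and let $e$ be the corresponding unit vector. Then $|\xi|^2+s^2\le R^2$. Put $K:=\delta^{-16}$ and
$$
\phi:=\frac{U^2}{|\xi|}\arctan\frac s{|\xi|},\qquad\kappa:=\min\{1,(2Kt-1)_+\}.
$$
We have $U^2/R^2\le\partial_s\phi\le1$ and $|\bar\nabla_\xi\phi|\le CU/|\xi|$. By \eqref{e:lag}, $|\xi(e^\top)|\le2G$ and $|e^\top|^2\ge\frac12-CG^2$. Therefore
$$
e\cdot\nabla\phi\ge\frac{U^2}{2R^2}-CG^2-\frac{CGU}{|\xi|},\qquad|e\cdot\nabla\kappa|\le C\,\frac{G+t}{|\xi|}\,\mathbf 1_{\{1/2\le Kt\le1\}}.
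$$
The field $X=\zeta^2\kappa\phi\,e$ has Lipschitz constant at most $C$. Insert it in \eqref{e:var}, and use $U^2/R^2\le tU^2/|\xi|^2$ where $\kappa<1$. We obtain
\begin{align*}
\cU&\le CH+C\int_{\{Kt\ge1/2\}}\zeta\,(G+U)\frac U{|\xi|}+C\int_{\{Kt\le1\}}\zeta^2U^2\frac t{|\xi|^2}\\
&\le CH+CK^{1/4}\sqrt{H\cI}+CK^{-1/2}\cI,
\end{align*}
which implies \eqref{e:s2}.

\smallskip
\noindent\textbf{Step 3: the function $f$.} We have $|\nabla\chi_i|\le CU/|\xi|^2$, and $|u_i|\le2U$ on the support of $\chi_i$. Also $m/|\xi|^2\le\delta^{-4}/R^2$. So \eqref{e:cacc} with $\beta=\zeta\sqrt m\,\chi_i$ gives
$$
\int\zeta^2m\chi_i^2|\nabla u_i|^2\le C\delta^{-4}\cU+CH.
$$
By \eqref{e:label},
$$
|\nabla f|\le2G+Cz\sum_i\chi_i|\nabla u_i|+Cz\,t^{-2}\,U/R.
$$
Moreover $mt^{-4}\le\delta^{-8}$, and $mf^2\le Ch^2$ by \eqref{e:fh}.

We now apply Lemma \ref{l:hardy} to $\zeta f$. To justify this, replace $\chi_i$ by $\frac12+(\chi_i-\frac12)\min\{1,t/\epsilon\}$. The resulting functions are Lipschitz with gradient at most $C/t$, and we may let $\epsilon\to0$ because $m/t^2$ is bounded. Using \eqref{e:s2} and $z^2=\delta^{26}$, we get
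\begin{equation}\label{e:s3}
\cF\le CH+Cz^2\delta^{-8}\cU\le CH+Cz^2\cI.
\end{equation}

\smallskip
\noindent\textbf{Step 4: conclusion.} On $N\cap\{t\le\delta^2\}$, \eqref{e:onN} gives
$$
1\le C\frac{D^2t^2}{\delta^2|\xi|^2}\le C\delta\,D^2\frac{t^{1/2}}{|\xi|^2}.
$$
On $N\cap\{t\ge\delta^2\}$ we use $D\le\sum\chi_iD_i\le2U+Mf$ and $(|\xi|+\delta R)^2\ge\delta^{1/2}|\xi|^2t^{-1/2}$. They give
$$
1\le C\delta^{-2}\frac{U^2}{R^2}+CM^2\delta^{-1/2}f^2\frac{t^{1/2}}{|\xi|^2}.
$$
Integrating, and using \eqref{e:s2} and \eqref{e:s3},
$$
\cN\le C\delta\,\cI+C\delta^{-2}\cU+CM^2\delta^{-1/2}\cF\le C\delta\,\cI+C\delta z^{-2}H.
$$
For small $\delta$ this and \eqref{e:s1} yield $\cN+\cY+\cI\le C\delta z^{-2}H$, and then $\cF\le CH$.

For the last estimate in \eqref{e:neck2} take $b=1/52$, so that $z^{2b}=\delta^{1/2}$. Since $(|\xi|+zR)^2\ge z^{2b}|\xi|^2t^{-2b}$, Lemma \ref{l:hardy} bounds the integral by $C\delta^{-1/2}\cY$.
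\end{proof}

\subsection{The energy of the necks}
We now bound the excess near the axis by the excess away from it and by the radial excess. The constant $C$ below does not depend on $\tau$.

\begin{proposition}\label{p:energy}
Let $\tau>0$ be small and $z\le\tau^{26}$. With $H=H(T,\bP)$ and $v=v(T)$,
\begin{equation}\label{e:energy}
\int_{B_1}(h^2+G^2)\le C\cR,\qquad\text{where}\quad\cR:=\tau H+\int_{B_4\cap\{|\xi|\ge\tau\}}h^2+(z+\sqrt H+v)\,v.
\end{equation}
\end{proposition}

\begin{proof}
By approximation we may assume $z>0$. Note that $\delta^{1/2}\le\tau$ and $\Lambda\le v^2$.

\smallskip
\noindent\textbf{Step 1: the size of $\rho_i$.} We show that
\begin{equation}\label{e:rho}
\int_{B_4}\sum_i\theta_i|\rho_i|^2\le C\cR.
\end{equation}
The integrand is at most $4D^2/M^2$. By \eqref{e:neck1}, the set $\{t\le\delta^2\}$ therefore contributes at most $CM^{-2}\delta^3\cdot\delta z^{-2}H=C\delta^2H$.

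On $N$ the integrand is at most $2f^2+Cz^2$, and $z^2\mu(N\cap B_4)\le C\delta H$. Off $N$ it is at most $f^2$. Indeed, suppose that $2D_1\le D_2$. Either $\chi_1=1$, or $|u_2|\le2|u_1|$, and in the second case $|\rho_1|\le|\rho_2|$.

It remains to integrate $f^2$ over $\{t\ge\delta^2\}$. The part where $|\xi|\le\tau$ contributes at most $C\tau^{3/2}H$, by \eqref{e:neck2}. Where $|\xi|\ge\tau$ we have $f\le Ch$, by \eqref{e:fh}.

\smallskip
\noindent\textbf{Step 2: Green's identity.} Let $\varphi$ be a smooth radial cutoff, supported in $B_4$ and equal to one on $B_2$, and write $\bar\nabla\varphi=-\varphi_1x$. Let $\theta:=\theta_1-\theta_2$. By \eqref{e:onN}, $\theta a$ has Lipschitz constant at most $C$. So \eqref{e:var} gives $\int\nabla(\varphi w)\cdot\nabla L=O(\Lambda)$ for $(w,L)=(a,a)$, $(\ell,\ell)$ and $(\theta a,\ell)$. We add the first two identities and subtract twice the third. Since $x^\top=x-x^\perp$, the result is
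\begin{align*}
\int\varphi\sum_i\theta_i|\nabla\rho_i|^2={}&\int\varphi_1\sum_i\theta_i|\rho_i|^2-\int\varphi_1\big[a\cdot a(x^\perp)+(\ell-2\theta a)\cdot\ell(x^\perp)\big]\\
&+2\int\varphi\,a\cdot\ell(\nabla\theta)+O(\Lambda).
\end{align*}
The first term on the right is bounded by \eqref{e:rho}. The second is at most $C(z+\sqrt H)v$, because $|a|+|\ell|\le h+Cz$.

For the third, let $e$ be a unit vector in the $y$ directions. By \eqref{e:lag},
$$
|e\cdot\nabla D_i|\le|\xi(e^\top)|+M|\nabla\rho_i|\le CM(G+z).
$$
Thus $|\ell(\nabla\theta)|\le CzM(G+z)\mathbf 1_N/D$. On $N$ we also have $|a|\le CD/M$. By \eqref{e:neck1}, the third term is at most
$$
Cz\int_{N\cap B_4}(G+z)\le C\delta^{1/2}H.
$$
So $\int_{B_2}\sum\theta_i|\nabla\rho_i|^2\le C\cR$. By \eqref{e:label} and \eqref{e:neck1}, also $\int_{B_2}G^2\le C\cR$.

\smallskip
\noindent\textbf{Step 3: the height.} Decompose $x$ along $\C^d\oplus S_i\oplus JS_i$. By \eqref{e:lag}, $|\xi^\perp|\le|x^\perp|+|x||\nabla\rho_i|+|\rho_i|$ for both $i$. Hence $\int_{B_2}|\xi^\perp|^2\le C\cR$.

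As $U$ is a one-homogeneous function of $\xi$ with Lipschitz constant one,
$$
\dv(U^2\xi)\ge(d+2)U^2-2U|\xi^\perp|\ge U^2-|\xi^\perp|^2.
$$
Multiply this field by a cutoff between $B_1$ and $B_2$, and by a cutoff between $\{|\xi|\le\tau\}$ and $\{|\xi|\le2\tau\}$. The derivatives of the cutoffs contribute at most $C\tau U^2+CU^2\mathbf 1_{\{|\xi|\ge\tau\}}$ to the divergence. So \eqref{e:var} gives $\int_{B_1}U^2\le C\cR$.

Finally, at a given point choose $i$ with $D_i=D$, so that $\theta_i\ge1/2$. If $|u_i|=U$, then $h\le U+|\rho_i|$. Otherwise $|\xi|\le CD$, and comparing with both planes gives $h\le U+|\rho_i|+\min\{|\xi|,2zR\}$. In both cases
$$
h\le U+|\rho_i|+\frac{CzD}{|\xi|+zR}.
$$
Now \eqref{e:rho} and \eqref{e:neck2} give $\int_{B_1}h^2\le C\cR$.
\end{proof}

\subsection{Proof of \eqref{e:decay}}
The next lemma removes the integral from $\cR$ by changing the pair. A prime denotes quantities relative to $\bP'$.

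\begin{lemma}\label{l:blowup}
There is $C_0$ such that for every $\tau>0$ there is $\eps>0$ with the following property. Suppose that $\bd(T,\bC)+\Lambda+|\bP-\bC|\le\eps$ and $v(T)^2\le\eps H$, where $H=H(T,\bP)$. Then there is a pair $\bP'$ with
$$
|\bP'-\bP|\le C_0\sqrt H,\qquad\int_{B_4\cap\{|\xi'|\ge\tau\}}h'^2\le\tau H.
$$
\end{lemma}

\begin{proof}
It suffices to find such pairs along a subsequence of any sequence $T^j,\bP^j$ that satisfies the hypotheses with $\eps_j\to0$ and $H_j>0$. Note that $\Lambda_j\le H_j\to0$.

Fix $i$. By Allard's theorem, near any compact subset of $B_8\cap P_i^0\setminus V$ the current $T^j$ is eventually a multiplicity-one graph $\{x+Jw^j(x)\}$ over $P^j_i$. By elliptic estimates, a subsequence of $w^j/\sqrt{H_j}$ converges in $C^1_{\rm loc}$ to a field $w$ on $B_8\cap P_i^0\setminus V$. By \eqref{e:graph}, $w$ is curl-free and divergence-free, hence harmonic, and it is one-homogeneous. Write $w=(w_\Pi,w_V)$ according to $P_i^0=\Pi_i^0\times V$. On the graph we have $\iota=i$, so
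$$
\int|w|^2+|\nabla w_V|^2\le1.
$$

The subspace $V$ has codimension $d\ge2$ in $P_i^0$, hence zero capacity. So $w_V$ is harmonic across $V$, and being one-homogeneous it is linear. Since $\curl w=0$, the derivatives of $w_\Pi$ along $V$ are constant. Up to a linear map, $w_\Pi$ is therefore a one-homogeneous harmonic function on $\Pi_i^0\setminus\{0\}$, and so it is linear too.

Thus $w=A_ix$, with $A_i$ symmetric and trace-free and $|A_i|\le C$. Transport $A_i$ to $P_i^j$ by a unitary map close to the identity, and let $P_i'=\exp(\sqrt{H_j}JA_i)P^j_i$. Then $h'=o(\sqrt{H_j})$ uniformly on $\spt T^j\cap B_4\cap\{|\xi'|\ge\tau\}$.
\end{proof}

Let $\bP$ attain the minimum in \eqref{e:W}. Fix $\tau$, let $\eps(\tau)$ be given by the lemma, and take $\bd(T,\bC)+\Lambda$ small in terms of $\tau$. If $v^2>\eps(\tau)H$, then $W(T_{1/8})\le C\sqrt H\le C_\tau v$.

Otherwise we apply Proposition \ref{p:energy} to the pair $\bP'$ of the lemma. By \eqref{e:tri}, $H(T,\bP')\le CH$, and so
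$$
H(T_{1/8},\bP')\le C\tau H+C_\tau(z'v+v^2).
$$
The function $s\mapsto s/(z'+\sqrt s)$ is increasing and subadditive, and $z+\sqrt H\le C(z'+\sqrt H)$. Hence
$$
W(T_{1/8})\le C\sqrt\tau\,\frac H{z+\sqrt H}+C_\tau v=C\sqrt\tau\,W(T)+C_\tau v.
$$
Choosing $\tau$ small proves \eqref{e:decay}.\qed

\subsection{Proof of \eqref{e:loj}}
We first estimate the mass by means of the calibration.

\begin{lemma}\label{l:mass}
For every pair $\bP$ close enough to $\bC$,
$$
|E(T)|\le C\Big(\int_{B_2}h^2\Big)^{1/2}\Big(\int_{B_2}\frac{h^2}{(h_1+h_2)^2}\Big)^{1/2}+C\Lambda.
$$
\end{lemma}

\begin{proof}
Let $\phi:=\operatorname{Re}\Omega$. Since $\psi$ is radial, $E(T)=(T-\bP)(\psi\phi)+O(\Lambda)$.

Put $s:=h_1/(h_1+h_2)$, and let $p_i$ be the orthogonal projection onto $\Pi_i$. Choose Lipschitz functions $\alpha$, with values in $[0,1]$, and $\beta$, with values in $[-1,1]$, such that
$$
\alpha=1\text{ on }[0,\tfrac15],\quad\alpha=0\text{ on }[\tfrac25,1],\qquad\beta=1\text{ on }[0,\tfrac25],\quad\beta=-1\text{ on }[\tfrac35,1].
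$$
Define
$$
\Psi(x):=\big(\alpha(s)p_1\xi+\alpha(1-s)p_2\xi,\ y+i\beta(s)Zy\big).
$$
The sum $h_1+h_2$ is comparable to $|\xi|+|\eta|+|Zy|$. So $\Psi$ has Lipschitz constant at most $C$, and $|\Psi(x)-x|\le Ch(x)$. Its image lies in the union of $P_1$, $P_2$ and a set of dimension at most $k+1<n$. Also $h$ is uniformly small on $\spt T\cap B_4$. By the constancy theorem, $\Psi_\sharp T$ is an integer combination of $P_1$ and $P_2$ in $B_{7/2}$. Both coefficients equal one, because $T$ is close to $\bC$.

Let $\Psi_\lambda(x):=\lambda x+(1-\lambda)\Psi(x)$. The homotopy formula gives
$$
|(T-\bP)(\psi\phi)|\le\int_0^1\!\!\int_{B_{3/2}}\big|\big\langle(d\psi\wedge\phi)(\Psi_\lambda x),\,(x-\Psi x)\wedge d\Psi_\lambda\vec T\big\rangle\big|\,d\mu\,d\lambda.
$$
Where $\frac15\le s\le\frac45$, the integrand is at most $Ch\le Ch^2/(h_1+h_2)$.

Where $s<\frac15$, the map $\Psi$ is a linear projection onto $P_1$. At points of $P_1$ we have $\langle d\psi\wedge\phi,e\wedge\vec P_1\rangle=0$ for every vector $e$. Indeed, $\bar\nabla\psi$ is tangent to $P_1$, and $\vec P_1$ is a maximum point of $\phi$ on the Grassmannian. So here the integrand is at most $Ch(h+|\vec T-\vec P_1|)$.

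Since $\phi(\vec T)\ge1/2$, the oriented tilt $|\vec T-\vec P_1|$ is comparable to the unoriented one. Apply \eqref{e:cacc} to the projection onto $P_1^\perp$, with $\alpha(s)$ times a cutoff. This gives
\begin{equation}\label{e:tilt}
\int_{B_{r-1/2}\cap\{s<1/5\}}|\vec T-\vec P_1|^2\le C\int_{B_r}\frac{h^2}{(h_1+h_2)^2}+C\Lambda,\qquad r=2,4.
\end{equation}
The region $s>\frac45$ is symmetric. The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

Let $\bP$ attain the minimum in \eqref{e:W}, and put $\nu:=W(T)+v(T)$, which is small. Then
$$
H\le2z\nu+\nu^2,\qquad\Lambda\le\nu^2.
$$
If $\nu=0$, the lemma gives $E(T)=0$, so assume $\nu>0$. We have $h_1+h_2\ge c(|\xi|+zR)$ and $h\le D$. So for any pair with small $z>0$, \eqref{e:neck2} gives
\begin{equation}\label{e:X}
\int_{B_4}\frac{h^2}{(h_1+h_2)^2}+\int_{B_4}\frac{h^2}{R^2}\le Cz^{-2+1/26}H.
\end{equation}
Let $\sigma:=\frac1{16(n+2)^2}$. We distinguish three cases.

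\smallskip
\noindent\textbf{Case 1: $z\le\nu^{3/4}$.} Then $H\le3\nu^{7/4}$. Splitting at $|\xi|=\nu^{1/2}$ and using \eqref{e:tube}, we get $\int_{B_2}h^2/(h_1+h_2)^2\le C\nu^{3/4}$. Lemma \ref{l:mass} gives $|E(T)|\le C\nu^{5/4}$.

\smallskip
\noindent\textbf{Case 2: $\nu^{3/4}\le z\le\nu^\sigma$.} Then $H\le3z\nu$. Lemma \ref{l:mass} and \eqref{e:X} give
$$
|E(T)|\le Cz^{1/52}\nu+C\nu^2\le C\nu^{1+\sigma/52}.
$$

\smallskip
\noindent\textbf{Case 3: $z\ge\nu^\sigma$.} We look for a better pair. Set
$$
Y:=\nu^{1-2\sigma},\qquad\lambda:=\nu^{1/(4n+8)},\qquad s_0:=\lambda^{1/(n+2)}=\nu^{4\sigma}.
$$
Then $z\ge\lambda$, $H\le\nu$ and $\sqrt Y\le\lambda^2$.

The lower density bound gives $h\le CH^{1/(n+2)}\le C\lambda^4$ on $\spt T\cap B_4$. A point of $P_i\cap B_3$ with $R\ge\lambda/2$ is at distance at least $c\lambda^2$ from the other plane. In a ball of radius $c\lambda^2$ around it, $T$ lies within $C\lambda^4$ of $P_i$. It projects to $P_i$ with multiplicity one there, because $\Psi_\sharp T=\bP$. By compactness of minimizing currents and Allard's theorem, $T$ is there a graph $\{x+Jw_i(x)\}$ with $|\nabla w_i|\le1$. These graphs contain all of $\spt T\cap B_2\cap\{R\ge\lambda\}$. By \eqref{e:tilt} and \eqref{e:X},
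$$
\int_{P_i\cap B_3\cap\{R\ge\lambda\}}\Big(|\nabla w_i|^2+\frac{|w_i|^2}{R^2}\Big)\le CY.
$$

Define $w:=\min\{1,(R/\lambda-1)_+\}\,w_i$ on $P_i\cap B_3$. Then $\|w\|_{H^1}\le C\sqrt Y$. The set $P_i\cap B_3\cap\{R\le2\lambda\}$ has measure at most $C\lambda^3$. So \eqref{e:graph} gives
\begin{equation}\label{e:L1}
\|\dv w\|_{L^1}+\|\curl w\|_{L^1}+\|x\cdot\nabla w-w\|_{L^1}\le C\big(\lambda^{3/2}\sqrt Y+Y+\nu\big)\le C\lambda\sqrt Y.
\end{equation}
Mollify $w$ at scale $s_0$. This changes it by at most $Cs_0\sqrt Y$ in $L^2$. By \eqref{e:L1}, the Laplacian of the mollified field is at most $Cs_0^{-n-1}\lambda\sqrt Y=Cs_0\sqrt Y$. Hence there is a harmonic field $w_0$ on $P_i\cap B_{5/2}$ with $\|w-w_0\|_{L^2}\le Cs_0\sqrt Y$.

The functions $\dv w_0$, $\curl w_0$ and $x\cdot\nabla w_0-w_0$ are harmonic. Their integrals against any $\varphi\in C^1_c(B_{5/2})$ are at most $Cs_0\sqrt Y\|\varphi\|_{C^1}$. By the mean value property they are bounded by $Cs_0\sqrt Y$ on $B_2$. Expanding $w_0$ in homogeneous harmonic polynomials, we find a symmetric trace-free $A_i$ with
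$$
|A_i|\le C\sqrt Y,\qquad\|w-A_ix\|_{L^2(P_i\cap B_2)}\le Cs_0\sqrt Y.
$$

Let $P_i':=e^{JA_i}P_i$. By \eqref{e:X} and \eqref{e:tube}, the region $\{R\le3\lambda\}$ contributes at most $C\lambda^{3/2}Y$ to $\int_{B_2}h'^2$. Elsewhere we use the graphs. Altogether,
$$
\int_{B_2}h'^2\le Cs_0^2Y.
$$
Moreover $z'\ge z/2$, and $H(T,\bP')\le CY$ by \eqref{e:tri}. Applying Lemma \ref{l:mass} and \eqref{e:X} to $\bP'$, we conclude that
$$
|E(T)|\le Cs_0\,\nu^{-\sigma}Y+C\nu^2\le C\nu^{1+\sigma}.
$$

In all three cases \eqref{e:loj} holds with $\gamma=\sigma/52$. This completes the proof of Theorem \ref{t:loj}.\qed

\section{Special Lagrangian cycles and applications}\label{s:app}

For transverse planes Theorem \ref{t:uniq} is contained in \cite{AA,Si1}. We therefore assume that the planes of $\bC$ meet in positive dimension.

\subsection{Technical preliminaries}
In the chosen Darboux coordinates, $T_r$ is $\Lambda_r$-special Lagrangian for small $r$, with $\Lambda_r=C_1r$. For a cycle in $\C^n$ and large $r$ we take $\Lambda_r=0$. In both cases the mass ratios are bounded, by monotonicity. In this section constants may depend on $T$.

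The first variation along $f(x)x$ gives, for $f\in C^1_c(B_9)$,
\begin{equation}\label{e:scale}
r\frac d{dr}\int f\,d\|T_r\|=-\int x^\perp\cdot\bar\nabla f\,d\|T_r\|+O(\Lambda_r\|f\|_{C^1}).
\end{equation}
Take $f=\psi$. For large $C_2$, the function $\cE(r):=E(T_r)+C_2\Lambda_r$ then satisfies
$$
r\cE'(r)\ge c\int_{B_{1/2}}|x^\perp|^2\,d\|T_r\|+\Lambda_r.
$$
So $\cE$ is nondecreasing. Since $\bC$ is a tangent cone, $\cE(r)\to0$ as $r\to0$, or as $r\to\infty$ in the second case.

Let $\Delta(r):=\cE(64r)-\cE(r)$. Integrating the last inequality over $[18r,64r]$ bounds $\int_{B_9}|x^\perp|^2d\|T_r\|+\Lambda_r$ by $C\Delta(r)$. With \eqref{e:scale} this gives
\begin{equation}\label{e:move}
v(T_r)^2\le C\Delta(r),\qquad\bd(T_s,T_r)\le C\Delta(r)^{1/2}\quad\text{for }s\in[r/8,r].
\end{equation}

\subsection{Proof of Theorem \ref{t:uniq}}
Given $r_0$, put $r_j:=8^{-j}r_0$, $W_j:=W(T_{r_j})$ and $\Delta_j:=\Delta(r_j)$. For a small constant $c_0>0$ define
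$$
F_j:=\cE(r_{j-2})+\cE(r_{j-1})+c_0W_j^2.
$$

\noindent\textbf{Step 1: one scale.} Suppose that Theorem \ref{t:loj} applies to $T_{r_j}$. As $W$ is nondecreasing in $\Lambda$, \eqref{e:decay} and \eqref{e:move} give $W_{j+1}^2\le\frac12W_j^2+C\Delta_j$. So for small $c_0$,
$$
a_j^2:=F_j-F_{j+1}=\Delta_j+c_0(W_j^2-W_{j+1}^2)\ge c\,(\Delta_j+W_j^2),
$$
where we take $a_j\ge0$. By \eqref{e:loj},
\begin{equation}\label{e:F}
|F_j|+|F_{j+1}|\le C|E(T_{r_j})|+Ca_j^2\le Ca_j^{1+\gamma}.
\end{equation}
Let $\Phi(s):=\operatorname{sign}(s)|s|^{\gamma/(1+\gamma)}$. If $a_j>0$, then \eqref{e:F} gives $\Phi'\ge c/a_j$ between $F_{j+1}$ and $F_j$. With \eqref{e:move} we obtain
\begin{equation}\label{e:tele}
\bd(T_s,T_{r_j})\le Ca_j\le C\big(\Phi(F_j)-\Phi(F_{j+1})\big)\qquad\text{for }s\in[r_{j+1},r_j].
\end{equation}

\smallskip
\noindent\textbf{Step 2: uniqueness at a point.} Here $F_j\ge0$ for all $j$. Since $\bC$ is a tangent cone, we can choose $r_0$ so that $\bd(T_{r_0},\bC)$, $\Lambda_{r_0}$ and $F_0$ are as small as we wish.

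If Theorem \ref{t:loj} applies at the scales $r_0,\dots,r_j$, then summing \eqref{e:tele} gives
$$
\bd(T_{r_{j+1}},\bC)\le\bd(T_{r_0},\bC)+C\Phi(F_0).
$$
So it also applies at $r_{j+1}$, and by induction at every scale. By \eqref{e:tele}, $T_r$ is Cauchy for $\bd$ as $r\to0$. Thus every tangent cone has mass measure $\|\bC\|$, and being calibrated it equals $\bC$.

\smallskip
\noindent\textbf{Step 3: the rate.} By \eqref{e:F}, $F_j-F_{j+1}\ge cF_j^{2/(1+\gamma)}$. Hence $F_j\le Cj^{-(1+\gamma)/(1-\gamma)}$. Summing \eqref{e:tele} from $j$ on, we get $\bd(T_r,\bC)\le C\Phi(F_j)\le Cj^{-\gamma}$ for $r\le r_j$. This is \eqref{e:rate}.

\smallskip
\noindent\textbf{Step 4: uniqueness at infinity.} Here $\cE\le0$. Fix a large $r_*$, and let $r_0>r_*$ belong to a sequence along which $T_{r_0}\to\bC$. Then $F_0\le c_0W_0^2$, and $F_{j+1}\ge2\cE(r_*)$ whenever $r_j\ge r_*$. The induction of Step 2 can therefore be continued down to the scale $r_*$. It gives
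$$
\bd(T_{r_*},\bC)\le\bd(T_{r_0},\bC)+C\Phi(W_0^2)+C\Phi(|\cE(r_*)|).
$$
Letting first $r_0\to\infty$ and then $r_*\to\infty$ concludes the proof.\qed

\subsection{Proof of Corollary \ref{c:top}}
A minimizing cone invariant along an $(n-2)$-dimensional subspace is the product of that subspace with a two-dimensional minimizing cone. The latter is a sum of planes with integer multiplicities. If the cone is calibrated and has density $2$, it is thus either a double plane or a pair of planes. In the second case Theorem \ref{t:uniq} applies.

Now let $T$ be a special Lagrangian cone close to a pair $\bC$. If the planes of $\bC$ are transverse, Allard's theorem splits $T$ into two cones, each close to a multiplicity-one plane. By the same theorem each of them is a plane. Otherwise we use \eqref{e:decay}, with $v(T)=0$ and $T_{1/8}=T$, to get $W(T)=0$. So $T$ is supported in a pair of planes close to $\bC$. By the constancy theorem it equals that pair.\qed

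\end{document}
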